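# Very weak solutions to the $p$-Laplace system in Lipschitz domains: a Jerison–Kenig theorem below the natural exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Dirichlet problem for the $p$-Laplace system with right hand side $\operatorname{div}|f|^{p-2}f$ in an arbitrary bounded Lipschitz domain. For $p\ge2$ we prove existence and the natural $L^q$ gradient estimate whenever $p-\frac1{2(p-1)}<q<p+1$. An explicit range is also obtained for $p<2$. The range depends neither on the domain nor on the dimensions. Its lower end is the Jerison–Kenig exponent $\frac32$ when $p=2$, and its distance from $p$ is asymptotically optimal along a sequence $p\to\infty$. The proof rests on a nonlinear substitute for duality, which turns estimates above the natural exponent into estimates below it.

## 1. Introduction

Fix $1<p<\infty$, $d\ge2$, $N\in\mathbb N$, and write $S(z)=|z|^{p-2}z$. In a bounded Lipschitz domain $\Omega\subset\mathbb R^d$ we look for distributional solutions $u:\Omega\to\mathbb R^N$ of

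$$\operatorname{div}S(\nabla u)=\operatorname{div}S(f)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega, \tag{1.1}$$

which obey

$$\|\nabla u\|_{L^q(\Omega)}\le c\,\|f\|_{L^q(\Omega)} . \tag{1.2}$$

Bulíček and Schwarzacher [6] constructed such solutions for $p-\varepsilon\le q\le p$. Their $\varepsilon>0$ is not explicit and depends on $\Omega$, $d$ and $N$. For the Laplacian much more is true. By the theorem of Jerison and Kenig [15], every $q\in[\frac32,3]$ is admissible in every Lipschitz domain, and for $d\ge3$ no other exponent is. This suggests the following question.

*Q: For which $q$ is (1.1) solvable, with the estimate (1.2), in all Lipschitz domains?*

To state our answer, put

$$\varepsilon_p=\frac1{2(p-1)}\ \text{ if }p\ge2,\qquad \varepsilon_p=\frac{(p-1)^2}{2}\ \text{ if }p\le2,\qquad q^+=\max\Big\{p+1,\frac{pd}{d-1}\Big\}.$$

Note that $p-\varepsilon_p>\max\{1,p-1\}$.

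**Theorem 1.1.** *Let $\Omega$ be a bounded Lipschitz domain and $p-\varepsilon_p<q<q^+$. For every $f\in L^q(\Omega;\mathbb R^{d\times N})$, problem (1.1) has a distributional solution $u\in W^{1,q}_0(\Omega;\mathbb R^N)$.*

*Moreover, every solution in this space satisfies (1.2) with $c=c(p,q,d,N,\Omega)$.*

In particular, a very weak $p$-harmonic map in $W^{1,q}_0(\Omega;\mathbb R^N)$ vanishes identically. For $p\ge2$ there is little room to enlarge the range, even when $N=1$.

**Theorem 1.2.**

*(a) If $p\le d-1$ and $q>p+1$, there are a bounded Lipschitz domain and a bounded $f$ for which the weak solution is not in $W^{1,q}$.*

*(b) If $p\le d-1$ and $\max\{1,p-1\}<q<p-\frac1p$, then (1.2) fails in some bounded Lipschitz domain.*

*(c) Let $\gamma>\frac12$. For every large $d$ there are $p\in(d-1,d)$, a bounded Lipschitz domain $\Omega\subset\mathbb R^d$, and a nonzero solution $u\in W_0^{1,p-\gamma/p}(\Omega)$ of (1.1) with $f=0$.*

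So for $2\le p\le d-1$, the largest $\varepsilon$ that works in all Lipschitz domains lies between $\frac1{2(p-1)}$ and $\frac1p$. The exponent $q=p-\frac1p$ is the one for which $\frac q{p-1}$ is conjugate to $p+1$. By (c), this formally dual exponent is not the right one in general, and the factor $\frac12$ in $\varepsilon_p$ cannot be increased for large $p$.

We review the earlier work. Estimates for $q>p$ go back to Iwaniec [12] and Caffarelli and Peral [7]. In Lipschitz domains, Savaré's Besov estimates [18] lead to the exponent $\frac{pd}{d-1}$. The cones studied by Akman, Lewis and Vogel [2] show that this exponent cannot be raised when $p>d-1$.

For $q$ slightly below $p$, a priori estimates are due to Iwaniec [13], Iwaniec and Sbordone [14] and Lewis [16]. Global versions in rough domains are in [1, 6, 5], and Orlicz growth is treated in [19]. In [1, 6, 5] the admissible distance from $p$ comes from a perturbation argument and depends on the domain. Even in a ball one cannot reach every $q>\max\{1,p-1\}$, as shown by Colombo and Tione [8] and Schikorra [20].

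The part $q\ge p$ of Theorem 1.1 combines known techniques, and we include it because the rest depends on it. The contribution of this paper is the range $q<p$. In the linear theory that range follows by passing to the adjoint operator, which has no counterpart here. Its replacement is the next result. Let

$$a_p=\frac{(p+1)\varepsilon_p}{1+\varepsilon_p}\le\min\{1,p-1\}.$$

**Theorem 1.3 (nonlinear duality).** *Let $\Omega$ be a bounded open set in which Hardy's inequality (2.1) holds for all exponents. Let*

$$p-\varepsilon_p<q<p<r,\qquad a:=\frac{r(p-q)}{r-q}<a_p .$$

*Assume that for $N=1$ and every $f\in L^r$, the weak solution of (1.1) lies in $W^{1,r}_0(\Omega)$ and satisfies (1.2) with the exponent $r$. Then, for every $N$, all solutions $u\in W^{1,q}_0(\Omega;\mathbb R^N)$ satisfy (1.2) with the exponent $q$.*

The role of the adjoint solution is played by a positive $p$-superharmonic function $h$ built from $u$. Roughly speaking, we test the system with $u|u|^{-a}h^a$ and the equation for $h$ with $|u|^{p-a}h^{a+1-p}$. A pointwise inequality of Picone type compares the two results, as Green's identity does when $p=2$.

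Boundary values of infinite energy can be treated as well.

**Corollary 1.4.** *Let $\Omega$ be a bounded Lipschitz domain, $p-\varepsilon_p<q\le p$, $f\in L^q$ and $u_0\in W^{1,q}(\Omega;\mathbb R^N)$. Then the system in (1.1) has a solution $u\in u_0+W^{1,q}_0$. Every such solution satisfies $\|\nabla u\|_q\le c(\|f\|_q+\|\nabla u_0\|_q)$.*

We do not determine the exact lower threshold for a fixed $p\ne2$, and we do not claim that $\varepsilon_p$ is close to optimal for $p$ near $1$. Uniqueness for general $f\in L^q$ is not asserted.

Section 2 collects the quoted results. Section 3 contains the Picone inequality and Section 4 the local theory. The global estimates are proved in Section 5 and existence in Section 6. Section 7 gives the examples of Theorem 1.2.

## 2. Preliminary

We write $\langle g\rangle_B$ for the mean of $g$ over a ball $B$, and $\kappa B$ for the concentric ball with $\kappa$ times the radius. We put

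$$\rho(x)=\operatorname{dist}(x,\partial\Omega),\qquad B_x=B(x,\rho(x)/2).$$

Constants $c$ may change from line to line. They never depend on the small parameters $\theta,\kappa,\tau$ below. Constants that depend on $\theta$ are denoted by $C_\theta$.

In a bounded Lipschitz domain, Hardy's inequality

$$\|u/\rho\|_s\le c\|\nabla u\|_s,\qquad u\in W^{1,s}_0(\Omega),\quad 1<s<\infty, \tag{2.1}$$

holds. By the Hahn–Banach theorem, (2.1) implies that each $\mu$ with $\rho\mu\in L^s$ can be written as $\mu=-\operatorname{div}F$ with $\|F\|_s\le c\|\rho\mu\|_s$. Conversely, in any bounded open set, $\nabla u\in L^s$ and $u/\rho\in L^s$ imply $u\in W^{1,s}_0$.

Fubini's theorem gives, for $g\ge0$ and $0<\kappa\le1$,

$$c^{-1}\int_\Omega g\,dx\le\int_\Omega\langle g\rangle_{\kappa B_x}\,dx\le c\int_\Omega g\,dx. \tag{2.2}$$

With $\beta=\min\{1,p-1\}$ we have

$$|S(z)-S(z')|\le c|z-z'|^\beta(|z|+|z'|)^{p-1-\beta}. \tag{2.3}$$

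A map $v\in W^{1,p}_{\rm loc}$ is called $p$-harmonic if $\operatorname{div}S(\nabla v)=0$. By Uhlenbeck's theorem ([24]; see [10] for all $p>1$), there is $\alpha>0$ such that every $p$-harmonic map in a ball $B$ satisfies

$$\sup_{\frac12B}|\nabla v|\le c\langle|\nabla v|\rangle_B,\qquad \operatorname*{osc}_{\kappa B}\nabla v\le c\kappa^\alpha\langle|\nabla v|\rangle_B\quad(0<\kappa\le\tfrac12). \tag{2.4}$$

Let $P=\nabla\Delta^{-1}\operatorname{div}$ be the projection onto gradient fields on $\mathbb R^d$, acting on each column, and let $Q=I-P$.

**Lemma 2.1.** *For $1<s<\infty$, the norm of $P$ on $L^s(\mathbb R^d;\mathbb C^{d\times N})$ is at most $\max\{s,s'\}-1$.*

*Proof.* Write $\tilde F=e^{t\Delta}F$. The bilinear embedding of Nazarov and Volberg, in the Hilbert space valued form of Petermichl, Slavin and Wick [17], states that

$$2\int_0^\infty\!\!\int_{\mathbb R^d}|\nabla\tilde F|\,|\nabla\tilde G|\,dx\,dt\le(\max\{s,s'\}-1)\|F\|_s\|G\|_{s'} .$$

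By Plancherel's theorem, $\int PF\cdot G=2\iint\sum_{i,j}\partial_i\tilde F_j\cdot\partial_j\tilde G_i$. The claim follows from the Cauchy–Schwarz inequality. ∎

We also use the method of [7] in the form given by Shen.

**Lemma 2.2** ([22, Section 4.2], applied to $F^{1/2}$). *Let $1<s<t$, and let $F\in L^1(\mathbb R^d)$ and $g\in L^s(\mathbb R^d)$ be nonnegative and supported in a ball $B_0$. Suppose that for every ball $B$ of radius at most $R_0$ there are $F_B,R_B\ge0$ with $F\le F_B+R_B$ on $2B$ and*

$$\langle R_B^t\rangle_{2B}^{1/t}\le A\langle F\rangle_{4B},\qquad \langle F_B\rangle_{2B}\le\langle\theta F+g\rangle_{4B}.$$

*If $\theta$ is small in terms of $d,s,t,A,R_0,B_0$, then $\|F\|_s\le c(\|F\|_1+\|g\|_s)$.*

## 3. A Picone inequality for vector fields

For scalar functions the following lemma is Picone's inequality [3] when $a=0$. Scalar inequalities with $a>0$ were studied by Bobkov and Tanaka [4] for $(p,q)$-Laplace equations. We need a version for maps with an explicit range of $a$.

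**Lemma 3.1.** *Let $0\le a\le a_p$. At a point where $v\in\mathbb R^N\setminus\{0\}$ and $h>0$ are differentiable,*

$$S(\nabla h)\cdot\nabla\big(|v|^{p-a}h^{a+1-p}\big)\le S(\nabla v)\cdot\nabla\big(v|v|^{-a}h^a\big).$$

*Proof.* Put $s=|\nabla v|/|v|$, $\xi=\nabla|v|/|v|$ and $\eta=\nabla h/h$, so that $|\xi|\le s$. The right side minus the left side, divided by $|v|^{p-a}h^a$, equals

$$s^p+as^{p-2}\xi\cdot(\eta-\xi)-(p-a)|\eta|^{p-2}\eta\cdot\xi+(p-1-a)|\eta|^p .$$

This is affine in $a$, and nonnegative for $a=0$ by Young's inequality. So let $a=a_p$. The case $\eta=0$ is clear, and by homogeneity we may take $|\eta|=1$. It then suffices to show

$$|as^{p-1}-(p-a)s|\le(1-a)s^p+p-1-a .$$

The weighted arithmetic–geometric mean inequality gives

$$(p-a)s\le(1-a)s^p+as^{p-1}+(p-1-a).$$

It remains to prove

$$as^{p-1}\le(1-a)s^p+(p-a)s+(p-1-a). \tag{3.1}$$

Write $x=p-1$.

If $p\ge2$, then $a=\frac{p+1}{2p-1}$. After multiplication by $2p-1$, (3.1) follows from

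$$(p+1)s^{p-2}-(p-2)s^{p-1}\le\Big(1+\frac2x\Big)^x\le3x\le2p^2-2p-1 .$$

The first step is maximization in $s$. The second is an equality at $x=1$, and it holds for $x>1$ because the derivative of $x\log(1+2/x)$ is at most $\frac1{2x}$.

If $p<2$, then $a=\frac{x^2(x+2)}{2+x^2}$. Multiplied by $2+x^2$, the last two terms of (3.1) become

$$(2+2x-x^2)s+2x(1-x)\ge x\cdot3s+(1-x)\cdot2x\ge3\big(\tfrac23\big)^{1-x}x^{1-x}s^x\ge3x^2s^x .$$

This is at least $x^2(x+2)s^x$, as required. ∎

## 4. Local estimates below the natural exponent

For a field $G:\mathbb R^d\to\mathbb R^{d\times N}$ put

$$D(G)=|QG|+|PS(G)|^{1/(p-1)}.$$

This measures how far $G$ is from being the gradient of a $p$-harmonic map. The use of complex powers in the next proof goes back to [13, 14]. We obtain the explicit range by exploiting the symmetry of $P$ and its positivity on $L^2$.

**Proposition 4.1.** *Let $p-\varepsilon_p<q_0<p$. There is $c$ such that $\|G\|_q\le c\|D(G)\|_q$ for all $q\in[q_0,p]$ and all $G\in L^q(\mathbb R^d;\mathbb R^{d\times N})$.*

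*Proof.* Otherwise there are $q_k\to q\in[q_0,p]$ and simple functions $G_k$ with $\|G_k\|_{q_k}=1$ and $\|D(G_k)\|_{q_k}\to0$. For $|\operatorname{Re}z|<1$ put

$$g_k(z)=|G_k|^{q_k(1-z)/2-1}G_k,\qquad \Phi_k(z)=\int Pg_k(z)\cdot g_k(-z)\,dx,$$

where the product is bilinear. The field $g_k(z)$ has norm one in $L^{2/(1-\operatorname{Re}z)}$. The function $\Phi_k$ is holomorphic and even, and Lemma 2.1 gives

$$|\Phi_k(z)|\le\frac2{1-|\operatorname{Re}z|}-1.$$

On the imaginary axis $g_k(-z)=\overline{g_k(z)}$, so there $0\le\Phi_k\le1$.

We have $g_k(1-2/q_k)=G_k$ and $g_k(1-2(p-1)/q_k)=S(G_k)$. By Montel's theorem, a subsequence therefore converges to a function $\Phi$ with

$$\Phi(z_1)=1,\quad\Phi(z_0)=0,\qquad z_1=1-\frac2q,\quad z_0=\frac{2(p-1)}q-1 .$$

If $p<2$, replace $(\Phi,p,q)$ by $(1-\Phi,\,p',\,\frac q{p-1})$. This preserves the last display and the condition $p-\varepsilon_p<q\le p$. So we may assume that $p\ge2$, that $\Phi$ is even, and that

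$$|\Phi(z)|\le\frac2{1-|\operatorname{Re}z|},\qquad|\Phi|\le1\ \text{ on }i\mathbb R .$$

Let $\varepsilon=p-q$. Then $z_0-z_1=2\varepsilon/q\ge0$ and $z_0+z_1=2(p-2)/q\ge0$. Since $\Phi$ is even, this forces $|z_1|<z_0$.

Take $z_0<w<1$ and $M\ge\frac2{1-w}$, and set

$$b(z)=\frac{\sin\frac{\pi(z_0-z)}{2w}}{\sin\frac{\pi(z_0+z)}{2w}} .$$

In the strip $0\le\operatorname{Re}z\le w$, this function vanishes only at $z_0$, and that zero is simple. Its modulus is one on both edges and tends to one at infinity. The three lines theorem for $\Phi/b$ yields

$$|\Phi(t)|\le M^{t/w}\,b(t),\qquad0\le t<z_0 . \tag{4.1}$$

*Case $p\le3$.* Here $3p+8\varepsilon\le3p+\frac4{p-1}\le11$, which means $z_0\le\frac5{11}$. Choose $w=\frac{10}{11}$ and $M=22$. Then $b(t)=\frac{1-k}{1+k}\le e^{-2k}$, where

$$k=\tan\frac{\pi t}{2w}\Big/\tan\frac{\pi z_0}{2w}\ge\frac{\pi t}{2w}.$$

Hence $|\Phi(t)|\le(22e^{-\pi})^{t/w}$, and $22<e^\pi$. If $z_1\ne0$, this contradicts $\Phi(|z_1|)=1$. If $z_1=0$, it contradicts $\Phi(0)=1$, $\Phi'(0)=0$.

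*Case $p>3$.* Let $y=\frac1{p-1}<\frac12$, so that $\varepsilon<y/2$ and $z_1>0$. Choose $w=\frac{p-1}q$. Then

$$\frac2{1-w}=\frac2y\Big(y+\frac1{1-\varepsilon}\Big)\le\frac2y\,e^{3y/2}=:M,\qquad 2<\log M<\frac2{y^2}.$$

At $t=z_1$, (4.1) gives

$$1\le\varepsilon M^{1-y-\varepsilon y}\,\frac{\pi y}{\sin\pi y}.$$

The right side increases with $\varepsilon\in(0,y/2)$, so

$$1\le\frac{\pi y}{\sin\pi y}\exp\Big(\frac{3y}2-\Big(y+\frac{y^2}2\Big)\log M\Big)\le\frac{\pi y}{\sin\pi y}\,e^{-y/2-y^2}.$$

The Taylor series of $\log\frac{\pi y}{\sin\pi y}$ in $y^2$ has positive coefficients. Thus

$$\log\frac{\pi y}{\sin\pi y}\le4y^2\log\frac\pi2<2y^2\le\frac y2+y^2,$$

a contradiction. ∎

The estimate is stable under a small truncated increase of the exponent.

**Lemma 4.2.** *Let $p-\varepsilon_p<q_0<p$. There are $\delta\in(0,\frac1{d-1}]$ and $c$ such that, for all $\Lambda>0$, $q\in[q_0,p]$ and $G\in L^q$,*

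$$\int\Theta(|G|)^q\,dx\le c\int\Theta(D(G))^q\,dx,\qquad\text{where }\ \Theta(t)=t\min\{t,\Lambda\}^\delta .$$

*Proof.* Let $\varphi(t)=\min\{t,\Lambda\}^\delta$ and $\hat G=\varphi(|G|)G$. Let $T\in\{P,Q\}$, and let $s$ range in a compact subset of $(1,\infty)$. We claim that for small $\delta$ and all $G\in L^s$,

$$\int|T\hat G|^s\le c\int\Theta(|TG|)^s+c\,\delta\int|\hat G|^s, \tag{4.2}$$

with $c$ independent of $\delta$ and $\Lambda$.

Given $\mu=\Theta(\lambda)>0$, write $\hat G=\varphi(\lambda)G+R$. With $\ell=|\log(\mu/|\hat G|)|$ we have $|\log(\varphi(\lambda)/\varphi(|G|))|\le\delta\ell$. Hence $|R|\le\delta\ell e^{\delta\ell}|\hat G|$.

Fix $\sigma>0$ such that $s-\sigma$ stays away from $1$. We split $R$ according to whether $|\hat G|\le\mu$, and use the boundedness of $T$ on $L^{s\pm\sigma}$. This gives

$$|\{|T\hat G|>3\mu\}|\le|\{\Theta(|TG|)>\mu\}|+c\int_{\{|\hat G|\le\mu\}}\Big|\frac R\mu\Big|^{s+\sigma}+c\int_{\{|\hat G|>\mu\}}\Big|\frac R\mu\Big|^{s-\sigma}.$$

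Multiply by $\mu^{s-1}$ and integrate in $\mu$. The last two terms contribute at most

$$c\int|\hat G|^s\,dx\int_0^\infty(\delta\ell e^{\delta\ell})^{s\pm\sigma}e^{-\sigma\ell}\,d\ell\le c\,\delta\int|\hat G|^s\,dx,$$

which proves (4.2).

Observe that $S(\hat G)=\min\{|S(G)|,\Lambda^{p-1}\}^\delta S(G)$. We apply (4.2) once to $Q$ and $G$ with $s=q$, and once to $P$ and $S(G)$ with $s=\frac q{p-1}$ and truncation level $\Lambda^{p-1}$. Together with Proposition 4.1 for $\hat G\in L^q$, this gives

$$\int|\hat G|^q\le c\int\Theta(D(G))^q+c\,\delta\int|\hat G|^q.$$

For small $\delta$ the last term is absorbed. ∎

**Lemma 4.3 (compactness).** *Let $p-\varepsilon_p<q\le p$. Suppose that $v_j\rightharpoonup v$ in $W^{1,q}(B)$, that $f_j\to0$ in $L^q(B)$, and that $\operatorname{div}S(\nabla v_j)=\operatorname{div}S(f_j)$ in $B$. Then $v\in W^{1,p}_{\rm loc}(B)$ is $p$-harmonic and $\nabla v_j\to\nabla v$ in $L^q_{\rm loc}(B)$.*

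*Proof.* Fix $q_0\in(p-\varepsilon_p,q)$. It suffices to argue along a subsequence, so let $S(\nabla v_j)\rightharpoonup\overline S$ in $L^{q/(p-1)}$. Then $\operatorname{div}\overline S=0$.

Let $\eta\ge0$ be a cut-off function in $B$ such that $\eta$ and $\zeta=\eta^{p-1}$ are smooth. We have

$$Q(\eta\nabla v_j)=-Q(\nabla\eta\otimes v_j),\qquad P(\zeta X)=\nabla\Delta^{-1}(\nabla\zeta\cdot X)\quad\text{if }\operatorname{div}X=0\text{ in }B. \tag{4.3}$$

We apply the second identity to $X=S(\nabla v_j)-S(f_j)$. Rellich's theorem and the decay $P(\zeta X)=O(|x|^{-d})$ show that $G_j=\eta\nabla v_j$ satisfies

$$QG_j\to Q(\eta\nabla v)\ \text{ in }L^t(\mathbb R^d),\qquad PS(G_j)\to P(\zeta\overline S)\ \text{ in }L^{t/(p-1)}(\mathbb R^d) \tag{4.4}$$

for $q_0\le t\le q$.

Call an exponent $s$ *good* if, for all balls $B'\Subset B$,

$$\sup_{\Lambda>0}\ \limsup_{j\to\infty}\int_{B'}\min\{|\nabla v_j|,\Lambda\}^s\,dx<\infty .$$

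The exponent $q$ is good. If $s\ge q$ is good, we can choose $\Lambda_j\to\infty$ so slowly that

$$G_j'=G_j\,\mathbf 1_{\{|\nabla v_j|\le\Lambda_j\}}$$

is bounded in $L^s$. The remainder $G_j''=G_j-G_j'$ tends to zero in $L^{q_0}$, and $S(G_j)=S(G_j')+S(G_j'')$. This has two consequences.

First, $G_j'\rightharpoonup\eta\nabla v$ in $L^s$ and $S(G_j')\rightharpoonup\zeta\overline S$ in $L^{s/(p-1)}$. Since $\eta$ is arbitrary, (4.3) and Sobolev's embedding give

$$D_\infty:=|Q(\eta\nabla v)|+|P(\zeta\overline S)|^{1/(p-1)}\in L^t(\mathbb R^d)\qquad\text{for }q_0\le t\le\tfrac{sd}{d-1}.$$

Second, by interpolation, (4.4) holds for $G_j'$ and all $q_0\le t<s$.

If $s\le p$, Lemma 4.2 gives, for these $t$ and uniformly in $\Lambda$,

$$\limsup_j\int\Theta(|G_j'|)^t\le c\int D_\infty^{t(1+\delta)}<\infty.$$

Since $|\{|\nabla v_j|>\Lambda_j\}|\to0$, the exponent $t(1+\delta)$ is good. After finitely many steps we reach a good exponent $s>p$.

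For this $s$ we use (4.4) with $t=p$ and find

$$\int S(G_j')\cdot G_j'=\int PS(G_j')\cdot G_j'+\int S(G_j')\cdot QG_j'\longrightarrow\int\zeta\overline S\cdot\eta\nabla v .$$

Hence $\int(S(G_j')-S(\eta\nabla v))\cdot(G_j'-\eta\nabla v)\to0$, and so $G_j'\to\eta\nabla v$ in $L^p$. In particular $\overline S=S(\nabla v)$, and $v$ is $p$-harmonic.

Finally, (4.4) with $t=q$ holds for both $G_j$ and $G_j'$. Therefore $D(G_j'')\to0$ in $L^q$, and Proposition 4.1 gives $G_j''\to0$ in $L^q$. ∎

**Lemma 4.4.** *Let $p-\varepsilon_p<q\le p$ and $0<\theta<\frac12$. There are $\kappa\in(0,\theta]$ and $C_\theta$ with the following property. Let $u\in W^{1,q}(B)$ solve $\operatorname{div}S(\nabla u)=\operatorname{div}S(f)$ in a ball $B$ of radius $R$, and put*

$$U^q=\langle|\nabla u|^q+C_\theta|f|^q\rangle_B.$$

*Then there is $Z\in\mathbb R^{d\times N}$ such that*

$$|Z|\le cU,\qquad\langle|\nabla u-Z|^q+|f|^q\rangle_{\kappa B}\le\theta^qU^q. \tag{4.5}$$

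*Moreover,*

$$\langle|\nabla u|^q\rangle_{\frac12B}\le\theta\langle|\nabla u|^q\rangle_B+C_\theta\langle|f|^q+|u/R|^q\rangle_B. \tag{4.6}$$

*Proof.* By scaling, let $R=1$. Take $c$ from (2.4), and choose $\kappa\le\theta$ with $c\kappa^\alpha<\theta$.

Suppose that (4.5) fails with $C_\theta=j$ for some $u_j,f_j$. Normalize so that $U=1$ and $\langle u_j\rangle_B=0$. Then $f_j\to0$. By Lemma 4.3, a subsequence of $\nabla u_j$ converges in $L^q(\kappa B)$ to $\nabla v$, where $v$ is $p$-harmonic and $\langle|\nabla v|\rangle_B\le1$. Taking for $Z$ the value of $\nabla v$ at the centre, we get a contradiction from (2.4).

If (4.6) fails with $C_\theta=j$, normalize so that $\langle|\nabla u_j|^q\rangle_B=1$. Then $f_j\to0$ and $u_j\to0$ in $L^q$, while $\langle|\nabla u_j|^q\rangle_{\frac12B}\ge\theta$. This contradicts Lemma 4.3. ∎

## 5. Uniform a priori estimates

We begin above the natural exponent. The translation argument in the next proof is Savaré's [18].

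**Proposition 5.1.** *Let $\Omega$ be a bounded Lipschitz domain, $p\le q<q^+$ and $f\in L^q$. Then the weak solution $u\in W^{1,p}_0$ of (1.1) lies in $W^{1,q}_0$ and satisfies (1.2).*

*Proof.* Testing with $u$ gives $\|\nabla u\|_p\le\|f\|_p$. So let $p<q<r<q^+$, and extend $u$ and $f$ by zero.

Let $B$ be a small ball. Suppose that $v\in W^{1,p}(4B)$ vanishes outside $\Omega$ and is $p$-harmonic in $\Omega\cap4B$. We claim that

$$\langle|\nabla v|^r\rangle_{2B}^{1/r}\le c\,\langle|\nabla v|^p\rangle_{4B}^{1/p}. \tag{5.1}$$

By covering, scaling and (2.4), it suffices to bound $\int_{B_1}|\nabla v|^r$ in the following situation:

$$\Omega\cap B_8=\{x_d>\psi(x')\}\cap B_8,\qquad \psi\text{ Lipschitz},\qquad\psi(0)=0,\qquad\int_{B_8}|\nabla v|^p=1.$$

Let $m=\min\{|v|,k\}$ and $\gamma\ge0$, and let $\eta$ be a cut-off function. Testing with $\eta^pm^\gamma v$ gives

$$\int\eta^pm^\gamma|\nabla v|^p\le p^p\int|\nabla\eta|^pm^\gamma|v|^p.$$

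Moser's iteration and Poincaré's inequality now yield $\sup_{B_2}|v|\le c$.

Next take $\zeta\in C_c^\infty(B_4)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_2$. For $0<t<1$ put $v^t=v(\cdot-te_d)$ and $v_t=v+\zeta(v^t-v)$. By convexity,

$$|\nabla v_t|^p\le(1-\zeta)|\nabla v|^p+\zeta|\nabla v^t|^p+p|\nabla v_t|^{p-1}|\nabla\zeta|\,|v^t-v| .$$

Hence $\int(|\nabla v_t|^p-|\nabla v|^p)\le ct$. Since $v_t-v\in W^{1,p}_0(\Omega\cap B_8)$, the equation gives

$$\int\Big(|\nabla v_t|^p-|\nabla v|^p-pS(\nabla v)\cdot(\nabla v_t-\nabla v)\Big)dx\le ct.$$

The integrand is nonnegative. On $B_2\cap\{x_d<\psi(x')+t\}$, where $v_t=0$, it equals $(p-1)|\nabla v|^p$. Therefore

$$\int_{B_2\cap\{\rho<t\}}|\nabla v|^p\,dx\le ct\qquad\text{for all }t>0 . \tag{5.2}$$

For $x\in B_1\cap\Omega$ we apply (2.4) in $B_x$. Caccioppoli's inequality gives $|\nabla v|\le c\rho^{-1}$, and (5.2) gives $|\nabla v|\le c\rho^{-(d-1)/p}$. Thus $|\nabla v|\le c\rho^{-1/(q^+-p)}$. Summing over dyadic layers, we obtain

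$$\int_{B_1}|\nabla v|^r\le c\sum_{k\ge0}2^{-k}\,2^{k(r-p)/(q^+-p)}\le c ,$$

which proves (5.1).

Now let $v$ be the $p$-harmonic replacement of $u$ in $\Omega\cap4B$. Then $\int_{4B}|\nabla v|^p\le\int_{4B}|\nabla u|^p$. We test both equations with $u-v$ and use

$$|z-z'|^p\le\theta(|z|^p+|z'|^p)+C_\theta(S(z)-S(z'))\cdot(z-z').$$

After renaming $\theta$, this gives

$$\langle|\nabla u-\nabla v|^p\rangle_{4B}\le\langle\theta|\nabla u|^p+C_\theta|f|^p\rangle_{4B}.$$

Lemma 2.2, applied with $F=|\nabla u|^p$, $s=q/p$ and $t=r/p$, yields (1.2). Finally, $W^{1,p}_0\cap W^{1,q}=W^{1,q}_0$ in a Lipschitz domain. ∎

**Proof of Theorem 1.3.** The definition of $a$ means that

$$\frac{p-a}q+\frac ar=1 . \tag{5.3}$$

Let $u\in W^{1,q}_0$ be a solution, normalized by $\|\nabla u\|_q=1$. Apply (4.6) in $B_x$ with one fixed small parameter, integrate in $x$, and use (2.2). This gives

$$1\le c\big(\|f\|_q+\|u/\rho\|_q\big). \tag{5.4}$$

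Now let $\theta$ be small, let $\kappa$ and $C_\theta$ be as in Lemma 4.4, and suppose that

$$\|f\|_q\le\theta,\qquad C_\theta\|f\|_q^q\le1 . \tag{5.5}$$

We show that $\|u/\rho\|_q$ is then bounded by $c$ times a positive power of $\theta$. For $\theta$ small enough this contradicts (5.4). So $\|f\|_q$ is bounded from below, which is (1.2).

*Step 1. A slowly varying majorant.* Define $V>0$ in $\Omega$ by

$$V(x)^q=\int_\Omega\frac{\rho(y)}{(\rho(y)+|x-y|)^{d+1}}\Big(|\nabla u|^q+\Big|\frac u\rho\Big|^q+C_\theta|f|^q\Big)(y)\,dy .$$

The integral of the kernel with respect to $x$ is bounded, and $\rho(y)+|x-y|\ge\rho(x)$. With (2.1) and (5.5) we get

$$\|V\|_q\le c,\qquad|\nabla V|\le c\,\frac V\rho,\qquad\big\langle|\nabla u|^q+|u/\rho|^q+C_\theta|f|^q\big\rangle_{B_x}\le cV(x)^q .$$

In particular, $V$ changes at most by a bounded factor on each $B_x$.

*Step 2. Smoothing the solution.* Let $v(y)=\langle u\rangle_{\frac\kappa4B_y}$. This map is locally Lipschitz, and

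$$\nabla v(y)=\frac1{|B_1|}\int_{B_1}\Big(I+\frac\kappa8\nabla\rho(y)\otimes z\Big)\nabla u\Big(y+\frac\kappa8\rho(y)z\Big)\,dz .$$

Let $Z_x$ be the matrix given by (4.5) for the ball $B_x$. If $y\in\frac\kappa2B_x$, then $\frac\kappa4B_y\subset\kappa B_x$, and these two balls have comparable measure. Since $\int_{B_1}z\,dz=0$, it follows that

$$|\nabla v-Z_x|\le c\theta V(x)\quad\text{on }\tfrac\kappa2B_x.$$

Thus $|\nabla v|\le cV$ in $\Omega$. Fubini's theorem gives $\langle|v|\rangle_{\frac12B_x}\le c\langle|u|\rangle_{B_x}$. Poincaré's inequality gives $\langle|u-v|^q\rangle_{\frac\kappa2B_x}\le c(\kappa\rho(x)V(x))^q$. Altogether, using (2.2),

$$|\nabla v|+|v|/\rho\le cV,\qquad\|(u-v)/\rho\|_q\le c\theta . \tag{5.6}$$

Put $E=S(\nabla v)-S(\nabla u)+S(f)\in L^{q/(p-1)}(\Omega)$. By (1.1), (2.3) and (4.5),

$$\operatorname{div}S(\nabla v)=\operatorname{div}E,\qquad\langle|E|\rangle_{\frac\kappa2B_x}\le c\,\theta^\beta V(x)^{p-1}. \tag{5.7}$$

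*Step 3. The dual function.* Let $K=V^{q/r}$, and let $h\in W^{1,p}_0(\Omega)$ be the scalar solution of

$$-\operatorname{div}S(\nabla h)=K^{p-1}/\rho . \tag{5.8}$$

By the remark after (2.1), the right side equals $-\operatorname{div}S(g)$ for some $g$ with $\|g\|_r\le c\|K\|_r\le c$. Put $H=h/\rho\ge0$. The hypothesis of the theorem and (2.1) give $\|H\|_r\le c$. By (5.3) and Hölder's inequality,

$$\int_\Omega V^{p-a}H^a\,dx\le c. \tag{5.9}$$

On $B_x$, the right side of (5.8) is comparable to its value at $x$. Comparison with the radial solution for constant data gives $h(x)\ge c^{-1}\rho(x)K(x)$. Harnack's inequality [21] then gives $\sup_{\frac12B_x}h\le ch(x)$. The gradient bound for bounded data [9, 23], after scaling, yields

$$|\nabla h|\le cH\quad\text{in }\Omega.$$

So $H$, too, changes at most by a bounded factor on each $B_x$.

*Step 4. Testing.* Let $\tau=\theta^{\beta/p}$ and define

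$$w=\max\{|v|,\tau\rho V\},\qquad\phi=v\,w^{-a}h^a,\qquad\chi=w^{p-a}h^{a+1-p}.$$

We have $\tau\rho V\le w\le c\rho V$ and $|\nabla w|\le cV$. Since $a\le\min\{1,p-1\}$,

$$|\nabla\phi|+|\phi|/\rho\le c\tau^{-a}V^{1-a}H^a,\qquad|\nabla h|^{p-1}\big(|\nabla\chi|+\chi/\rho\big)\le cV^{p-a}H^a .$$

By (5.3), the first bound shows that $\phi\in W^{1,s}_0$, where $s$ is conjugate to $\frac q{p-1}$. So $\phi$ is admissible in (5.7). Using (2.2) and (5.9) we obtain

$$\int_\Omega S(\nabla v)\cdot\nabla\phi=\int_\Omega E\cdot\nabla\phi\le c\,\theta^\beta\tau^{-a}\int_\Omega V^{p-a}H^a\le c\tau^{p-a}. \tag{5.10}$$

By the second bound, we may test (5.8) with $\chi\min\{1,(k\rho-1)_+\}$ and let $k\to\infty$. This gives

$$\int_\Omega\chi\,\frac{K^{p-1}}\rho=\int_\Omega S(\nabla h)\cdot\nabla\chi . \tag{5.11}$$

On the set $\{|v|>\tau\rho V\}$, Lemma 3.1 says that $S(\nabla h)\cdot\nabla\chi\le S(\nabla v)\cdot\nabla\phi$.

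Almost everywhere on the complement, $w=\tau\rho V$ and $|\nabla w|\le cw/\rho$. There we have

$$|S(\nabla h)\cdot\nabla\chi|\le c\tau^{p-a}V^{p-a}H^a$$

and, by Young's inequality,

$$S(\nabla v)\cdot\nabla\phi\ge(h/w)^a\big(|\nabla v|^p-c\tau V|\nabla v|^{p-1}\big)\ge-c\tau^{p-a}V^{p-a}H^a .$$

Put $W=|v|/\rho$. Combining these bounds with (5.9)–(5.11), we arrive at

$$\int_\Omega W^{p-a}H^{a+1-p}K^{p-1}\,dx\le c\tau^{p-a}. \tag{5.12}$$

*Step 5. Conclusion.* We have $W\le cV$, and $V^{q-p+a}=K^a$ by (5.3). Where $\tau H\le K$, it follows that

$$W^q\le cW^{p-a}K^a\le c\,\tau^{a+1-p}\,W^{p-a}H^{a+1-p}K^{p-1}.$$

Where $\tau H>K$, we have $W^q\le cK^r\le c\tau^rH^r$. Hence (5.12) gives $\int_\Omega W^q\le c\tau$. Together with (5.6),

$$\|u/\rho\|_q\le c\big(\theta+\tau^{1/q}\big).$$

This is the required bound. ∎

## 6. Existence of a solution

**Proof of Theorem 1.1.** For $q\ge p$ everything follows from Proposition 5.1 and the uniqueness of weak solutions.

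Let $q=p-\varepsilon$ with $0<\varepsilon<\varepsilon_p$. As $r\uparrow p+1$,

$$\frac{r\varepsilon}{r-q}\longrightarrow\frac{(p+1)\varepsilon}{1+\varepsilon}<a_p.$$

So Proposition 5.1 and Theorem 1.3 give (1.2) for all solutions in $W^{1,q}_0$.

To construct a solution, choose bounded $f_k\to f$ in $L^q$, and let $u_k\in W^{1,p}_0$ be the corresponding weak solutions. By (1.2), a subsequence satisfies

$$u_k\rightharpoonup u\ \text{ in }W^{1,q}_0,\qquad S(\nabla u_k)\rightharpoonup\overline S\ \text{ in }L^{q/(p-1)},\qquad|\nabla u_k|^q\,dx\overset{*}{\rightharpoonup}\nu ,$$

where $\nu$ is a finite measure. Then $\operatorname{div}\overline S=\operatorname{div}S(f)$, and it remains to identify $\overline S$.

Almost every $x\in\Omega$ is a Lebesgue point of $\nabla u$ and $\overline S$ at which the balls $B=B(x,R)$ satisfy

$$\langle|S(f)-S(f(x))|^{q/(p-1)}\rangle_B\to0\ \text{ as }R\to0,\qquad m_x:=\limsup_{R\to0}\frac{\nu(\overline B)}{|B|}<\infty .$$

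Subtracting the constant $S(f(x))$ from $S(f_k)$ does not change the system. So (4.5) and (2.3) give

$$\big|S(\langle\nabla u_k\rangle_{\kappa B})-\langle S(\nabla u_k)\rangle_{\kappa B}\big|\le c\theta^\beta\Big\langle|\nabla u_k|^q+C_\theta|S(f_k)-S(f(x))|^{\frac q{p-1}}\Big\rangle_B^{\frac{p-1}q}.$$

Letting $k\to\infty$ and then $R\to0$, we find

$$|S(\nabla u(x))-\overline S(x)|\le c\,\theta^\beta m_x^{(p-1)/q}.$$

Since $\theta$ is arbitrary, $\overline S=S(\nabla u)$. ∎

**Proof of Corollary 1.4.** The map $u-u_0$ solves (1.1) with the datum $\tilde f$ defined by

$$S(\tilde f)=S(f)+S(\nabla u-\nabla u_0)-S(\nabla u).$$

By (2.3), $|\tilde f|\le\theta|\nabla u|+C_\theta(|f|+|\nabla u_0|)$. The estimate follows from (1.2) by absorption. For existence, we also approximate $u_0$ in $W^{1,q}$ by smooth maps and pass to the limit as above. ∎

## 7. Optimality of the range

In this section $N=1$. For parts (a) and (b) of Theorem 1.2 we use a domain whose complement has thin spikes ending on a set of codimension $p+1$.

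Let $p\le d-1$. Choose a compact subset $\mathcal C$ of the unit ball of $\mathbb R^{d-1}$ that is Ahlfors regular of dimension $d-1-p$. A self-similar Cantor set will do, or a point if $p=d-1$. With $\ell(x')=\operatorname{dist}(x',\mathcal C)$, $L>1$ and $0<t\le1$, define

$$\Omega_L=\big\{x\in B_{100}:x_d>-\min\{L\ell(x'),50\}\big\},\qquad\Sigma_t=\bigcup_{z\in\mathcal C}\overline{B}((z,4t),t).$$

Then $\Omega_L$ is a Lipschitz domain, $|\Sigma_t|$ is comparable to $t^{p+1}$, and $\rho\le5t$ on $\Sigma_t$.

**Lemma 7.1.** *There is $c_0\in(0,1)$ such that for each $\Lambda\ge2$ one can choose $L$ with the following property. If $u\ge0$ is a weak supersolution in $\Omega_L$ and $m(t)=\inf_{\Sigma_t}u$, then for $t\le1/\Lambda$,*

$$m(t)\ge c_0\,m(\Lambda t),\qquad m(\Lambda t)\ge c_0\,\Lambda^{-1/(p-1)}m(t).$$

*Proof.* In this proof the constants $c$ are independent of $\Lambda$ and $L$. Fix $z\in\mathcal C$, and put $R=\Lambda t$ and $B=B((z,0),20R)$. Let $F$ be either $\Sigma_R\cap\frac14\overline B$ or $\Sigma_t\cap\frac14\overline B$.

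In the first case $F$ contains a ball of radius $R$, so $\operatorname{cap}_p(F,B)\ge c^{-1}R^{d-p}$.

In the second case $\operatorname{cap}_p(F,B)\ge c^{-1}\Lambda^{-1}R^{d-p}$. To see this, let $\varphi\in C_c^\infty(B)$ satisfy $\varphi\ge1$ on $F$. For $z'\in\mathcal C$ with $|z'-z|\le R$, Poincaré's inequality along the radii $t_k=5\cdot2^kt\le50R$ gives

$$1\le c\sum_kt_k\,\langle|\nabla\varphi|^p\rangle_{B((z',0),t_k)}^{1/p}.$$

Averaging over $z'$ with respect to the regular measure on $\mathcal C$ yields

$$1\le c\sum_k\big(t_kR^{d-1-p}\big)^{-1/p}\|\nabla\varphi\|_p\le c\big(tR^{d-1-p}\big)^{-1/p}\|\nabla\varphi\|_p,$$

which is the asserted bound.

Let $u_0$ and $u_1$ be the capacitary potentials of $F$ in $B$ and in $B\cap\Omega_L$, respectively. By the comparison principle, $u\ge u_1\inf_Fu$. By [11, Lemma 6.21],

$$u_0\ge b:=c^{-1}\big(R^{p-d}\operatorname{cap}_p(F,B)\big)^{1/(p-1)}\quad\text{on }\tfrac12B .$$

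Rescale so that $R=1$, and put

$$\xi=\min\{1,(1-\Lambda x_d)_+\}\cdot\min\Big\{1,\frac{\log_+(20/\ell)}{\log L}\Big\}.$$

Then $\xi=1$ on $B\setminus\Omega_L$ and $\xi=0$ on $F$. Since $|B\cap\{\ell<s\}|\le cs^p$, we have $\|\nabla\xi\|_{L^p(B)}\to0$ as $L\to\infty$, uniformly in $z$ and $t$.

The function $(1-\xi)u_0$ competes with $u_1$, and $\frac12(u_0+u_1)$ competes with $u_0$. Hence

$$\|\nabla u_1\|_p\le\|\nabla u_0\|_p+\|\nabla\xi\|_p,\qquad\|\nabla(u_0+u_1)\|_p\ge2\|\nabla u_0\|_p .$$

By uniform convexity, $u_1-u_0\to0$ in $W^{1,p}_0(B)$ as $L\to\infty$, uniformly in $z$ and $t$.

So for large $L$, we have $u_1\ge b/2$ on at least half of each of the balls $B((z,4t),t)$ and $B((z,4R),R)$. The triples of these balls lie in $B\cap\Omega_L$. The weak Harnack inequality therefore gives $u_1\ge c^{-1}b$ on both balls. As $z$ was arbitrary, the two claims follow. ∎

**Proof of Theorem 1.2.** In (a) and (b) we take $\Omega=\Omega_L$ and $t=\Lambda^{-k}$. The number $\eta=\log(1/c_0)/\log\Lambda$ can be made as small as we wish.

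(a) Let $u\in W^{1,p}_0$ solve $-\operatorname{div}S(\nabla u)=1$, which corresponds to a bounded $f$. Lemma 7.1 gives $m(t)\ge t^\eta m(1)$, with $m(1)>0$. Thus

$$\int_{\Sigma_t}(u/\rho)^q\,dx\ge c^{-1}t^{\,p+1-q(1-\eta)} .$$

If $q>p+1$ and $\eta$ is small, this is unbounded as $t\to0$. By (2.1), $u\notin W^{1,q}$.

(b) Let $u\in W^{1,p}_0$ solve $-\operatorname{div}S(\nabla u)=t^{-p}\mathbf 1_{\Sigma_t'}$, where $\Sigma_t'=\bigcup_{z\in\mathcal C}B((z,4t),2t)$. By the remark after (2.1), this is (1.1) for some $f$ with

$$\|f\|_q\le c\,t^{(p+1)/q-1}.$$

Comparison on each of the balls gives $m(t)\ge c^{-1}$. So Lemma 7.1 and Poincaré's inequality yield

$$\|\nabla u\|_q\ge c^{-1}m(1)\ge c^{-1}t^{\,\eta+1/(p-1)} .$$

The condition $q<p-\frac1p$ is equivalent to $\frac{p+1}q-1>\frac1{p-1}$. Hence, for small $\eta$, (1.2) fails as $t\to0$.

(c) Fix $\delta\in(0,\frac12)$ with $1-\delta<\gamma$, and put

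$$p=d-1+\delta,\qquad\lambda=\frac{1-\delta+p^{-2}}{p-1}.$$

Let $\omega$ be the angle between $x$ and $e_d$. We use Krol's separation of variables (see [2]):

$$U=|x|^{-\lambda}\varphi(\omega),\qquad\varphi(\omega)=\exp\Big(-\int_0^\omega y\Big).$$

The function $U$ is $p$-harmonic provided that $J=(\sin\omega)^{d-2}(\lambda^2+y^2)^{\frac{p-2}2}y$ satisfies

$$J'=(\sin\omega)^{d-2}(\lambda^2+y^2)^{\frac{p-2}2}\big(\lambda p^{-2}+(p-1)y^2\big),\qquad J(0)=0. \tag{7.1}$$

Near $\omega=0$, the integrated form of (7.1) has a solution $y\ge0$ with $y=O(\omega)$, by the contraction principle. Let $[0,\omega_0)\subset[0,\pi)$ be its maximal interval of existence.

We claim that $\omega_0<\pi$ for large $d$. Suppose not, and set $j=J^{1/(p-1)}$ and $\sigma=\frac{d-2}{p-1}=1-\frac\delta{p-1}$. From (7.1) and the definition of $J$,

$$j(\pi/2)\ge\lambda p^{-3/(p-1)},\qquad j'\ge yj,\qquad j\le(\pi-\omega)^\sigma(\lambda+y).$$

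Therefore $(e^{-\lambda\omega}/j)'\le-e^{-\lambda\omega}(\pi-\omega)^{-\sigma}$. Integrating over $(\frac\pi2,\pi)$ gives

$$\delta\ge(p-1)\lambda\,p^{-3/(p-1)}e^{-\lambda\pi/2}.$$

As $d\to\infty$ the right side tends to $1-\delta>\delta$. This contradiction proves the claim.

Since $J$ is increasing, it follows that $y\to\infty$ as $\omega\to\omega_0$. By (7.1), the function $1/y$ solves a smooth differential equation near $\omega_0$ and has derivative $-1$ there. So $\varphi$ extends smoothly, with $\varphi(\omega_0)=0>\varphi'(\omega_0)$.

Let $\Omega=\{\omega<\omega_0,\ U>1\}$. This domain is bounded, and its boundary is $C^1$ away from the origin. Near the origin the boundary is the rotation of the curve $\omega=\varphi^{-1}(|x|^\lambda)$. That curve is $C^1$ up to the origin and makes the angle $\omega_0\in(0,\pi)$ with the axis. Hence $\Omega$ is Lipschitz.

The function $u=U-1$ is $p$-harmonic in $\Omega$ and vanishes on $\partial\Omega\setminus\{0\}$. It satisfies $|\nabla u|+|u|/|x|\le c|x|^{-\lambda-1}$. Thus $u\in W^{1,q}_0(\Omega)$ for

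$$q<\frac d{1+\lambda}=p-\frac{1-\delta+p^{-1}}{d-1+p^{-2}} .$$

For large $d$ this range contains $q=p-\gamma/p$. ∎
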